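# The $L^1$ mean of the exponential sum over primes has order $\sqrt{N\log N}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\int_0^1|\sum_{n\le N}\Lambda(n)e(n\alpha)|\,d\alpha\asymp\sqrt{N\log N}$. The best previous lower bound was Vaughan's $\sqrt N$, from 1988. The proof tests the sum against a Selberg-type weight, expanded in Ramanujan sums with moduli beyond $\sqrt N$. To control this weight we prove polynomial bounds for the Gowers $U^3$ norm of Dirichlet convolutions. These bounds also count four-term progressions of primes with a power-saving error term.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $S(\alpha)=\sum_{n\le N}\Lambda(n)e(n\alpha)$. By Parseval, $\|S\|_2\sim\sqrt{N\log N}$. The best known bounds for the $L^1$ mean are
$$\sqrt N\ll\|S\|_1\le(2^{-1/2}+o(1))\sqrt{N\log N},$$
due to Vaughan [V] and Goldston [Gol] respectively. Vaughan suggested that $\|S\|_1\sim C\sqrt{N\log N}$ for some $C>0$. His lower bound was reproved by Eckels, Jin, Ledoan and Tobin [EJLT], but to my knowledge its order has not been improved; see also the survey in [PR, §1]. We determine the order of magnitude.

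**Theorem 1.** *For all sufficiently large $N$,*
$$\int_0^1|S(\alpha)|\,d\alpha\asymp\sqrt{N\log N},$$
*and $|S(\alpha)|\gg\sqrt{N\log N}$ on a set of measure $\gg1$. Moreover, every set $A$ of primes up to $N$ satisfies*
$$\int_0^1\Big|\sum_{p\in A}e(p\alpha)\Big|\,d\alpha\gg\frac{|A|}{\pi(N)}\,|A|^{1/2}.$$

The last bound is sharp for all sets of positive relative density. We do not prove that Vaughan's constant $C$ exists.

For $f$ restricted to $[N]=\{1,\dots,\lfloor N\rfloor\}$, put
$$\widehat f(\xi)=\sum_nf(n)e(n\xi),\qquad\Delta_kf(n)=f(n)\overline{f(n+k)},\qquad\|f\|_{U^3[N]}^8=N^{-4}\sum_k\int_0^1|\widehat{\Delta_kf}|^4.$$
Let $c_r(n)$ be the Ramanujan sum, and let
$$\Lambda_R(n)=\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}c_r(n).\tag{1}$$

**Theorem 2.** *There is $c>0$ such that, with $R=N^{1/10}$,*
$$\|\mu\|_{U^3[N]}+\|\Lambda-\Lambda_R\|_{U^3[N]}\ll N^{-c},$$
*and*
$$\sum_{\substack{n,d\ge1\\n+3d\le N}}\ \prod_{i=0}^3\Lambda(n+id)=\frac34\prod_{p\ge5}\Big(1-\frac{3p-1}{(p-1)^3}\Big)N^2+O(N^{2-c}).$$

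The asymptotic formula is due to Green and Tao [GT]. After work of Tao and Teräväinen [TT], Leng [Le], and Leng, Sah and Sawhney [LSS], the best saving for such Gowers norms was $\exp(-(\log N)^c)$; see [MTW, Proposition 4.6] and [Te]. That method passes through nilsequences, which limits the saving. I know of no earlier power saving, even under GRH.

Both theorems rest on the next result. Call a Dirichlet convolution $a*b$ *admissible* at scale $N$ if $|a|,|b|\le1$, the function $a$ is supported on $[L,2L)$ for an integer $1\le L\le\sqrt N$, the function $b$ is supported on $[1,N/L]$, and one of the following holds:

- (Type I) $\sum_{m\in\mathbb Z}|b(m+1)-b(m)|\le2$;
- (Type II) $L\ge N^{1/100}$.

Call $f:[N]\to\mathbb C$ *$K$-decomposable* if $|f|\le K$ and $f$ agrees on $[N]$ with a linear combination of admissible convolutions whose coefficients have total absolute value at most $K$.

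**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $0<\eta\le1/C$, $N\ge N_0(\eta)$ and $K=N^\eta$. If $f$ is $K$-decomposable and $\|f\|_{U^3[N]}\ge1/K$, then there are $q\le K^C$, $j\in\mathbb Z$ and $y\le N$ with*
$$\Big|\sum_{n\le y,\ n\equiv j\ (q)}f(n)\Big|\ge N/K^C.$$

### Input from $L$-functions

Theorem 3 uses none. Theorem 2 uses the quasi-Riemann hypothesis, proved in the 2026 preprint [O, Theorem 1.1] and formalised in Lean (see also [Li]):

**(Q)** No Dirichlet $L$-function vanishes in $\Re s>7/8$.

Theorem 1 needs much less. Fix a small absolute $c_0>0$. Call $N$ *regular* if no $L(s,\chi)$, with $\chi$ real and primitive of conductor at most $N$, has a zero in $(1-c_0/\log N,1)$. We prove Theorem 1 for all large regular $N$ from classical results alone. Every large $N$ is regular, by (Q) or just by the nonexistence of Landau–Siegel zeros [Z].

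Even without these recent results, there are arbitrarily large regular $N$. Indeed, if a zero $\beta$ makes $N$ irregular, define $N'>N$ by $\beta=1-c_0/\log N'$. Then $N'$ is regular by the Landau–Page theorem.

### Method

Our method resembles an idea of Srivastav [S]. He inserts a Selberg weight into Vaughan's identity at a place where it changes nothing. He then expands it as in (1), using an identity of Kobayashi and Huxley. This spreads the exponential sum over Farey fractions, and the large sieve gains a factor $\sqrt{\log R}$.

We use a similar weight for a lower bound. Any combination of Ramanujan sums with moduli $r\le X$ is constant on primes $p>X$, so it too can be inserted for free. Moduli $r\le\sqrt N$ give Vaughan's bound, as in [EJLT]. We gain the missing $\sqrt{\log N}$ from the moduli $\sqrt N<r\le N^{1/2+\kappa}$.

In that range the Farey arcs overlap and the large sieve no longer suffices. We estimate a fourth moment instead. Four nearby Farey fractions have denominators given by four linear forms in two variables, so we need a power saving in a $U^3$ norm. Theorem 3 supplies it. Its proof combines Gowers's Freiman homomorphisms [Gow] with a Cauchy–Schwarz step in the spirit of Peluse and Prendiville's degree lowering [PP].

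**Notation.** We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|$ for the distance from $t$ to $\mathbb Z$. In §§2–3, $X\lesssim Y$ means $X\le K^{O(1)}Y$ with an absolute exponent. A map $\psi$ is a *Freiman $k$-homomorphism* if $\psi(x_1)+\dots+\psi(x_k)$ depends only on $x_1+\dots+x_k$.

## 2. A rigidity lemma

We first record two standard facts. The second goes back to Vinogradov.

**Lemma 4.** *Let $E$ be a set of at least $\delta L$ integers in $[L,2L)$, and let $H$ be an integer with $4/\delta\le H\le L$. Then $|E\cap(E-u)|\ge\delta^2L/16$ for at least $\delta^2H/16$ values $u\in[H]$.*

*Proof.* Cover $[L,2L)$ by at most $2L/H$ disjoint blocks of $H$ integers. By Cauchy–Schwarz, the number of pairs $\ell<\ell'$ of $E$ in a common block is at least $\frac12(|E|^2H/(2L)-|E|)\ge\delta^2HL/8$. The differences $u$ failing the stated bound account for at most $\delta^2HL/16$ pairs. Each other $u$ accounts for at most $L$. ∎

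**Lemma 5.** *Suppose $\|n\alpha\|\le\varepsilon\le\delta/12$ for at least $\delta H$ values $n\in[H]$. Then there is $1\le q\le18/\delta$ with $\|q\alpha\|\le18\varepsilon/(\delta^2H)$.*

*Proof.* Choose coprime $a,q$ with $q\le2H$ and $|q\alpha-a|\le1/(2H)$. Among $q$ consecutive integers $n$, at most $2\varepsilon q+3$ have $\|n\alpha\|\le\varepsilon$. Thus $\delta H\le(3H/q)(2\varepsilon q+3)$, which gives $q\le18/\delta$. One of the given $n$ is at least $\delta H$, and for it $n|q\alpha-a|=\|nq\alpha\|\le q\varepsilon$. ∎

**Lemma 6.** *Let $K\ge2$ and $K^{C_0}\le L\le M$, where $L$ is an integer and $C_0$ is a large absolute constant. Let $A\subset[L,2L)$ be a set of at least $L/K$ integers. Suppose that $\psi:A\to\mathbb T$ is a Freiman 2-homomorphism and that, for some $\theta$,*
$$\|\ell\psi(\ell)-\theta\|\le1/M\qquad(\ell\in A).$$
*Then there is an integer $1\le q\lesssim1$ such that $\|q\psi(\ell)\|\lesssim1/(LM)$ for $\gtrsim L$ elements $\ell\in A$.*

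*Proof.* The difference $\Psi(u)=\psi(\ell+u)-\psi(\ell)$ depends only on $u$. If $\ell,\ell+u\in A$, subtracting the two hypotheses gives
$$\|u\psi(\ell)+(\ell+u)\Psi(u)\|\le2/M.\tag{2}$$
If $A$ contains $\ell+\{0,u\}+\{0,v\}$, subtracting again gives $\|u\Psi(v)+v\Psi(u)\|\le4/M$.

Suppose $A$ contains a cube $\ell+\{0,u\}+\{0,v\}+\{0,w\}$ with $u,v,w>0$. Multiply the relations for $(u,v)$, $(u,w)$ and $(v,w)$ by $w$, $v$ and $-u$ respectively, and add. This gives
$$\|2vw\Psi(u)\|\le4(u+v+w)/M.\tag{3}$$

By Lemma 4, fix $1\le u\lesssim1$ such that $A_1=A\cap(A-u)$ has size $\gtrsim L$. Two more applications give a $\delta\gtrsim1$ with the following property, for every integer $H\in[4/\delta,L]$. There are at least $\delta H$ values $v\in[H]$, and for each of them at least $\delta H$ values $w\in[H]$, such that $A$ contains a cube with sides $u,v,w$.

Take $H=\lfloor\delta L/144\rfloor\ge u$. The right side of (3) is then at most $12H/M\le\delta/12$. Lemma 5 in the variable $w$ gives $q_v\lesssim1$ with $\|2q_vv\Psi(u)\|\lesssim1/M$. One value of $q_v$ occurs for $\gtrsim H$ values of $v$. Lemma 5 in the variable $v$ now gives $q'\lesssim1$ with $\|q'\Psi(u)\|\lesssim1/(LM)$.

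Put $q=q'u$. By (2), for $\ell\in A_1$ the class $q\psi(\ell)$ has a real representative $\rho(\ell)$ with $|\rho(\ell)|\lesssim1/M$. The real number $\ell\rho(\ell)$ has size $\lesssim1$ and lies within $q/M$ of $q\theta+\mathbb Z$. So there are a real $t$ and a set $A_2\subset A_1$ of size $\gtrsim L$ on which
$$|\rho(\ell)-t/\ell|\le q/(LM).\tag{4}$$

By two applications of Lemma 4 with $H=L$, the set $A_2$ contains some $\ell+\{0,v\}+\{0,w\}$ with $v,w\gtrsim L$. The alternating sum of $\rho$ over these four points is an integer of absolute value less than 1, hence zero. The alternating sum of $1/\ell$ equals
$$\int_0^v\!\!\int_0^w\frac{2\,dx\,dy}{(\ell+x+y)^3}\ge\frac{vw}{4L^3}\gtrsim\frac1L.$$
So (4) gives $|t|\lesssim1/M$, and then $|\rho(\ell)|\lesssim1/(LM)$ on $A_2$. ∎

## 3. Proof of Theorem 3

Dividing by $K$, we may assume $|f|\le1$ and $\|f\|_{U^3[N]}\gtrsim1$.

**Step 1: a Freiman homomorphism.** Take a prime $p\in(4N,8N]$. Parseval's identity modulo $p$ gives
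$$N^4\|f\|_{U^3[N]}^8\le N\sum_{|k|<N}\ \max_{\xi\in p^{-1}\mathbb Z/\mathbb Z}|\widehat{\Delta_kf}(\xi)|^2.$$
So for $\gtrsim N$ values of $k$ there is $\phi(k)\in p^{-1}\mathbb Z/\mathbb Z$ with
$$|\widehat{\Delta_kf}(\phi(k))|\gtrsim N.\tag{5}$$

We use two results of Gowers, both with polynomial bounds. By [Gow, Proposition 6.1], (5) implies that the graph of $\phi$ contains $\gtrsim p^3$ additive quadruples modulo $p$. By [Gow, Corollary 7.6], such a map is a Freiman 8-homomorphism on a subset of size $\gtrsim p$.

We thus have $B\subset(-N,N)$ with $|B|\gtrsim N$, on which (5) holds and $\phi$ is a Freiman 8-homomorphism. In particular,
$$\psi(k-k')=\phi(k)-\phi(k')$$
defines a Freiman 2-homomorphism $\psi$ on $B-B$.

**Step 2: using the convolution.** Choose $\epsilon_k$ of modulus 1 on $B$, and zero elsewhere, so that
$$\sum_{n\in[N]}f(n)\sum_k\epsilon_k\overline{f(n+k)}\,e(n\phi(k))\gtrsim N^2.$$
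By decomposability, the same bound holds in absolute value with the first factor $f(n)$ replaced by some admissible $(a*b)(n)$. Let $L$ be its parameter, and put $M=N/L\ge L$.

Remove the condition $n\in[N]$ by Fourier inversion. This costs a factor $\|\widehat{1_{[N]}}\|_1\ll\log N$ and replaces $\phi$ by $\phi_0=\phi+\xi_0$ for a constant $\xi_0$. Writing $n=\ell m$ and $z=\ell m+k$, we get
$$\sum_{L\le\ell<2L}\ \sum_{z\in[N]}\Big|\sum_mb(m)\,\epsilon_{z-\ell m}\,e\big(\ell m\,\phi_0(z-\ell m)\big)\Big|\gtrsim N^2.$$

Apply Cauchy–Schwarz, extend $z$ to $\mathbb Z$, and expand the square with variables $m$ and $m+h$. With $k=z-\ell m$, the phase is
$$\ell m\,\phi_0(k)-\ell(m+h)\,\phi_0(k-\ell h)=m\ell\,\psi(\ell h)-\ell h\,\phi_0(k-\ell h).$$
Sum over $m$ with $\ell,h,k$ fixed. If $n_B(d)\ll N$ counts the pairs in $B^2$ with difference $d$, we obtain
$$\sum_{L\le\ell<2L}\ \sum_{\substack{|h|<M\\ \ell h\in B-B}}n_B(\ell h)\,\big|\widehat{\Delta_hb}\big(\ell\psi(\ell h)\big)\big|\gtrsim N^2M.$$
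Hence there is a set $\mathcal E$ of $\gtrsim N$ pairs $(\ell,h)$ with
$$n_B(\ell h)\gtrsim N,\qquad\big|\widehat{\Delta_hb}\big(\ell\psi(\ell h)\big)\big|\gtrsim M.\tag{6}$$
We discard the at most $\sqrt N$ pairs with $h=0$.

**Step 3: $\psi$ is often nearly rational.** We claim that for $\gtrsim N$ pairs in $\mathcal E$,
$$\|q\psi(\ell h)\|\lesssim1/N\quad\text{for some }1\le q\lesssim1.\tag{7}$$

Let $C_1$ be a large absolute constant, and suppose first that $L\ge K^{C_1}$. There are $\gtrsim M$ values of $h$ that each lie in $\gtrsim L$ pairs of $\mathcal E$. Fix one. By the large sieve, the set where $|\widehat{\Delta_hb}|$ is as large as in (6) is covered by $\lesssim1$ arcs of radius $1/M$. So there is $\theta$ with $\|\ell\psi(\ell h)-\theta\|\le1/M$ for $\gtrsim L$ of these $\ell$. Lemma 6, applied to $\ell\mapsto\psi(\ell h)$ with a power of $K$ in place of $K$, proves the claim.

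If $L<K^{C_1}$, then $L<N^{1/100}$ because $\eta$ is small, so the convolution is of Type I. Then $\Delta_hb$ has total variation at most 4, and $|\widehat{\Delta_hb}(\xi)|\le1/\|\xi\|$. Now (6) gives (7) with $q=\ell$.

**Step 4: a large Fourier coefficient.** By the divisor bound, the pairs satisfying (7) give $\gtrsim N$ distinct products $\ell h$. By (6), there are therefore $\gtrsim N^2$ pairs $(k,k')\in B^2$ for which $\phi(k)-\phi(k')$ lies in a fixed union of $\lesssim1$ arcs of length $\lesssim1/N$.

Fix a $k'$ that occurs in $\gtrsim N$ of these pairs. The derivative of $\widehat{\Delta_kf}$ is $O(N^2)$. Cut the arcs into $\lesssim1$ pieces, so short that on each piece $\widehat{\Delta_kf}$ varies by less than half the lower bound in (5). Pigeonholing gives a single $\xi$ with $|\widehat{\Delta_kf}(\xi)|\gtrsim N$ for $\gtrsim N$ values of $k$. Therefore
$$N^3\lesssim\sum_k|\widehat{\Delta_kf}(\xi)|^2=\int_0^1|\widehat f(\alpha+\xi)|^2|\widehat f(\alpha)|^2\,d\alpha\le N\|\widehat f\|_\infty^2.$$
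So $|\widehat f(\alpha)|\gtrsim N$ for some $\alpha$.

**Step 5: a progression.** Let $W=K^{C_2}$ with $C_2$ a large absolute constant. Choose a reduced fraction $j/q$ with $q\le N/W$ and $|\alpha-j/q|\le W/(qN)$. If $q>W$, Vinogradov's Type I and Type II estimates [IK, Chapter 13] give
$$\sum_{n\le N}(a*b)(n)e(n\alpha)\ll N\,(W^{-1/2}+N^{-1/200})\log^2N$$
for every admissible convolution. This contradicts Step 4 when $C_2$ is large and $\eta$ is small.

Hence $q\le W$. Splitting $\widehat f(\alpha)$ into residue classes modulo $q$ and summing by parts finishes the proof. ∎

## 4. Four linear forms

**Lemma 7.** *Let $L_1,\dots,L_4$ be pairwise independent linear forms in two variables, with integer coefficients of size at most $H\le X$. Let $f_1,\dots,f_4$ be 1-bounded and supported on $[X]$. Let $P_1,P_2\subset[0,X]$ be arithmetic progressions of integers. Then*
$$\sum_{r\in P_1,\,s\in P_2}\ \prod_{i=1}^4f_i(L_i(r,s))\ll H^4X^2(\log X)^2\min_i\|f_i\|_{U^3[X]}.$$

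*Proof.* Reduce modulo a prime $p\in(4H^2X,8H^2X]$. There is no wraparound, and the forms remain pairwise independent.

The Fourier coefficients of $1_{P_1\times P_2}$ on $\mathbb F_p^2$ have absolute sum $O(\log^2p)$. Each character of $\mathbb F_p^2$ can be absorbed into $f_1$ and $f_2$ as linear phases, which do not change $U^3$ norms.

The generalised von Neumann inequality (three applications of Cauchy–Schwarz; see [GT]) bounds each resulting complete sum by $p^2\min_i\|f_i\|_{U^3(\mathbb F_p)}$. Finally, $\|f_i\|_{U^3(\mathbb F_p)}\le\|f_i\|_{U^3[X]}$. ∎

## 5. The sieve coefficients

Given Theorem 2, we could take $g=\mu$ in the next proposition. We modify $\mu$ so that Theorem 1 needs only regularity.

**Proposition 8.** *There is $c_1\in(0,1)$ such that, for every large regular $N$, there is $g:[N]\to\mathbb R$ with $|g|\ll1$ and the following property. For $\sqrt N\le X\le N$,*
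$$\|g\|_{U^3[X]}\le N^{-c_1},\qquad\sum_{\sqrt N<r\le X}\frac{g(r)\mu(r)}r\ge\frac12\log\frac X{\sqrt N}-O(1).$$

*Proof.* Gallagher's theorem [Ga, Theorem 7] provides absolute $c_2,c_3>0$ such that, for $\exp(\sqrt{\log x})\le P\le x^{c_2}$ and $x/P\le h\le x$,
$$\sum_{q\le P}\ \sum_{\substack{\chi\bmod q\\\text{primitive}}}\Big|\frac1h\sum_{x<p\le x+h}\chi(p)\log p-1_{\chi=1}\Big|\le x^{\beta-1}+O\big(e^{-c_3\log x/\log P}\big).\tag{8}$$
The term $x^{\beta-1}$ occurs only if a real character of conductor at most $P$ has an exceptional real zero $\beta$.

Let $N^{1/100}\le x\le N^{1/10}$. By regularity, $x^{\beta-1}\le e^{-c_0/100}$. Put $Q=N^\delta$, $P=Q^2$ and $h=x/Q$, with $\delta<1/200$ a sufficiently small constant. Then (8) is at most $1-\sigma$ for a constant $\sigma>0$.

*Exactly equidistributed weights on primes.* Consider the matrix
$$\Gamma_{\chi,\chi'}=\frac1h\sum_{x<p\le x+h}\chi(p)\overline{\chi'(p)}\log p,$$
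indexed by the primitive characters of conductor at most $Q$. For fixed $\chi'$, the products $\chi\overline{\chi'}$ are induced by distinct primitive characters of conductor at most $Q^2<x$. So $\|\Gamma-I\|_{\ell^1\to\ell^1}\le1-\sigma$.

Hence there is a vector $v$ with $\|v\|_1\le1/\sigma$ and $(\Gamma v)_\chi=1_{\chi=1}$. On the primes in $(x,x+h]$ define
$$\varpi(p)=\frac{\log p}h\,\Re\sum_{\chi'}v_{\chi'}\overline{\chi'(p)}.$$
Our family of characters is closed under conjugation, so $\sum_p\varpi(p)\chi(p)=1_{\chi=1}$ for each of its members. Thus $\varpi$ gives mass exactly $1/\varphi(q)$ to every reduced class modulo every $q\le Q$. Also $\sum_p|\varpi(p)|\ll1$.

*Definition of $g$.* Put $x_j=(1+1/Q)^j$, and let $\varpi_j$ be this weight on $(x_j,x_{j+1}]$. Let $J\asymp Q\log N$ be the least integer with $x_J\ge N^{1/100}$. Define
$$\nu=\frac1{J^2}\sum_{J\le i,j<2J}(\varpi_i*\varpi_j-\varpi_{i+j}),\qquad g(r)=\sum_{nm=r}n\,\nu(n)\,\mu(m).$$

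Since $|\varpi_j(p)|\ll J/p$, we have $|\nu(n)|\ll1/n$. The support of $\nu$ lies in $(N^{1/100},N^{1/20}]$ and consists of integers with all prime factors above $N^{1/100}$. An integer $r\le N$ has $O(1)$ such divisors, so $|g|\ll1$. Splitting $n$ dyadically shows that $g$ is $O(\log N)$-decomposable at scale $X$.

*Correlation with $\mu$.* We have $\sum|\nu(n)|\ll1$. Also $\sum\nu(n)\mu(n)=2+o(1)$, the error coming from squares of primes. Therefore
$$\sum_{\sqrt N<r\le X}\frac{g(r)\mu(r)}r=\sum_n\nu(n)\mu(n)\sum_{\substack{\sqrt N/n<m\le X/n\\(m,n)=1}}\frac{\mu^2(m)}m=\Big(\frac{12}{\pi^2}+o(1)\Big)\log\frac X{\sqrt N}+O(1).$$

*Uniformity.* Let $\mathcal C$ be a union of residue classes modulo some $q\le Q$. The functions $\varpi_i*\varpi_j$ and $\varpi_{i+j}$ give $\mathcal C$ the same mass, and both are supported on $(x_{i+j},x_{i+j+2}]$. Any $y$ lies in this interval for only $O(J)$ pairs $(i,j)$. So $\sum_{n\le y,\,n\in\mathcal C}\nu(n)\ll1/J$.

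By partial summation, for any $a$ and any $y\le N$,
$$\sum_{r\le y,\ r\equiv a\ (q)}g(r)\ll\sum_{m\le y}\frac y{mJ}\ll\frac yQ.$$
Theorem 3 at scale $X$, with $\eta=\delta/(2C)$, now gives $\|g\|_{U^3[X]}<X^{-\eta}\le N^{-\eta/2}$. ∎

## 6. Proof of Theorem 1

Let $N$ be large and regular, and take $g$ from Proposition 8. Put
$$Z=N^{c_1/100},\qquad X=Z\sqrt N.$$
Let $\mathcal F\subset\mathbb T$ be the set of reduced fractions $a/r$ with $\sqrt N<r\le X$. For $x=a/r\in\mathcal F$, define
$$y_x(\alpha)=\frac{g(r)}r\cdot2N\cdot1_{\|\alpha-x\|\le1/(4N)},\qquad T=\sum_{x\in\mathcal F}y_x.$$
The Fourier coefficients of $T$ are our sieve weight:
$$\int_0^1T(\alpha)e(n\alpha)\,d\alpha=\frac{\sin(\pi n/2N)}{\pi n/2N}\sum_{\sqrt N<r\le X}\frac{g(r)}r\,c_r(n).\tag{9}$$

For a prime $p$ we have $c_r(p)=\mu(r)+p\,\mu(r/p)1_{p\mid r}$. So (9) is $O(\log N)$ at every prime. By Proposition 8, it is positive and $\gg\log N$ at every prime in $(X,N]$.

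**Proposition 9.** $\|T\|_4\ll\sqrt{N\log N}$.

*Proof.* Put $V=\sum_xy_x^2$. Let $E=\sum y_{x_1}y_{x_2}y_{x_3}y_{x_4}$, summed over ordered quadruples of distinct points of $\mathcal F$. Newton's identity reads
$$E=T^4-6T^2V+3V^2+8T\sum_xy_x^3-6\sum_xy_x^4.$$
Since $|\sum y_x^3|\le V^{3/2}$ and $\sum y_x^4\le V^2$, Young's inequality gives
$$T^4\le2E+O(V^2).\tag{10}$$

*The integral of $V^2$.* For fixed $r,r'$, the map $(a,a')\mapsto a/r-a'/r'$ is $(r,r')$-to-one onto the multiples of $1/[r,r']$ in $\mathbb T$. So at most $rr'/N$ pairs satisfy $0<\|a/r-a'/r'\|\le1/(2N)$. Separating equal and unequal fractions,
$$\int_0^1V^2\ll N^3\sum_{r>\sqrt N}\frac1{r^3}+N^3\sum_{r,r'\le X}\frac{rr'/N}{(rr')^2}\ll N^2\log^2N.\tag{11}$$

*Parametrising $E$.* Take a quadruple whose four arcs meet. Lift $x_1$ to $a/r\in(0,1)$, and lift each $x_i$ to the nearby real fraction $a_i/r_i$.

Let $0<s<r$ and $a'$ satisfy $as-a'r=1$. Then $x_1\mapsto(r,s)$ is a bijection from $\mathcal F$ to the coprime pairs in
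$$\Omega=\{(r,s):\sqrt N<r\le X,\ 0<s<r\}.$$
The vectors $(a,r)$ and $(a',s)$ form a basis of $\mathbb Z^2$. So
$$(a_i,r_i)=u_i(a,r)+v_i(a',s),$$
where the vectors $(u_i,v_i)$ are primitive and pairwise independent, and $(u_1,v_1)=(1,0)$. Thus
$$r_i=L_i(r,s):=u_ir+v_is,\qquad x_i-x_j=\frac{D_{ij}}{r_ir_j},\qquad D_{ij}:=u_iv_j-u_jv_i.$$
We have $|v_i|=|D_{1i}|\le X^2/(2N)=Z^2/2$, and hence $|u_i|\le Z+Z^2/2\le Z^2$.

The four arcs meet in a set of length $(1/(2N)-\max|x_i-x_j|)_+$. Conversely, suppose we are given such vectors and a coprime pair in $\Omega$, with all $L_i\in(\sqrt N,X]$ and with this length positive. These data come from exactly one quadruple.

Put
$$\theta_i=\frac{\sqrt N}{\max(L_i,\sqrt N)},\qquad F=\theta_1\theta_2\theta_3\theta_4\Big(1-2\max_{i,j}|D_{ij}|\theta_i\theta_j\Big)_+.$$
Let $f_1=g1_{[X]}$ and $f_2=f_3=f_4=g1_{(\sqrt N,X]}$. We have shown that
$$\int_0^1E=8N\sum_{(u_i,v_i)}\ \sum_{\substack{(r,s)\in\Omega\\\gcd(r,s)=1}}F(r,s)\prod_{i=1}^4f_i(L_i(r,s)),\tag{12}$$
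where the outer sum has $O(Z^{12})$ terms.

*Estimating the inner sum.* We have $0\le F\le1$, and $F$ has Lipschitz constant $O(Z^6/\sqrt N)=O(Z^7/X)$. Divide $(0,X]^2$ into $\lceil Z^{21}\rceil^2$ equal squares. Discard those meeting the boundary of $\Omega$, and replace $F$ by a constant on each remaining square in $\Omega$. The error is $O(X^2Z^{-14})$.

Next insert $1_{\gcd(r,s)=1}=\sum_{d\mid r,\,d\mid s}\mu(d)$. The terms with $d>Z^{14}$ contribute $O(X^2Z^{-14})$ in total.

There remain $O(Z^{56})$ sums over products of two progressions. By Lemma 7 with $H=Z^2$, and Proposition 8 applied to $f_1$, each is
$$\ll Z^8X^2(\log X)^2N^{-c_1}=X^2Z^{-92}(\log X)^2.$$
So the inner sum in (12) is $O(X^2Z^{-14})$, and
$$\int_0^1E\ll NZ^{12}X^2Z^{-14}=N^2.$$
With (10) and (11), this proves the proposition. ∎

Now let $0\le w(p)\le1$ be weights on the primes $p\le N$, with $\Sigma=\sum_pw(p)\ge N^{3/5}$. Since $X\le N^{0.51}$, the primes $p\le X$ are negligible when we sum (9) against $w$. By Hölder's inequality,
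$$\Sigma\log N\ll\int_0^1\widehat w\,T\le\|\widehat w\|_{4/3}\|T\|_4\ll\|\widehat w\|_{4/3}\sqrt{N\log N}.$$
Also $\|\widehat w\|_{4/3}^2\le\|\widehat w\|_1\|\widehat w\|_2$ and $\|\widehat w\|_2\le\Sigma^{1/2}$. Therefore
$$\|\widehat w\|_1\gg\Sigma^{3/2}\,\frac{\log N}N.\tag{13}$$

Taking $w=1_A$ proves the assertion about sets when $|A|\ge N^{3/5}$. For smaller nonempty $A$ it follows from $\|\widehat{1_A}\|_1\ge1$.

Finally, take $w(p)=\log p/\log N$ in (13). Higher prime powers change $S$ by $O(N^{1/4}\log N)$ in $L^2$, so
$$\|S\|_1\gg\sqrt{N\log N}\asymp\|S\|_2.$$
The upper bound is Cauchy–Schwarz. The statement about a set of measure $\gg1$ follows from the Paley–Zygmund inequality. ∎

## 7. Proof of Theorem 2

**Gowers norms.** We use Vaughan's identities, which are the unweighted case of [S, Lemma 2.1]:
$$\mu=2\mu_{\le R}-\mu_{\le R}*\mu_{\le R}*1+(1*\mu_{>R})*\mu_{>R},$$
$$\Lambda=\Lambda_{\le R}+\mu_{\le R}*\log-\mu_{\le R}*\Lambda_{\le R}*1+(1*\mu_{>R})*\Lambda_{>R}.$$
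Also $\Lambda_R=\lambda*1$, where $\lambda$ is supported on $[R]$ and $|\lambda|\le N^{o(1)}$.

In the last term of each identity, split both factors dyadically and let $a$ be the shorter one. This gives Type II convolutions. All other terms give Type I convolutions, with $b(m)$ equal to $1$, $\log m/\log N$ or $1_{m=1}$ on $[1,N/L]$. Thus $\mu$ and $\Lambda-\Lambda_R$ are $N^{o(1)}$-decomposable.

By the standard contour argument, (Q) gives, uniformly for $q\le R$, $y\le N$ and all $j$,
$$\sum_{\substack{n\le y\\n\equiv j\ (q)}}\mu(n)\ll N^{9/10},\qquad\sum_{\substack{n\le y\\n\equiv j\ (q)}}\Lambda(n)=\frac{y\,1_{(j,q)=1}}{\varphi(q)}+O(N^{9/10}).$$
The mean of $c_r$ on the class $j\bmod q$ is $c_r(j)1_{r\mid q}$. Hence
$$\sum_{\substack{n\le y\\n\equiv j\ (q)}}\Lambda_R(n)=\frac yq\sum_{r\mid q}\frac{\mu(r)c_r(j)}{\varphi(r)}+O(R^2)=\frac{y\,1_{(j,q)=1}}{\varphi(q)}+O(R^2).$$
Theorem 3 with $\eta=1/(20C)$ now gives both norm bounds.

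**Progressions.** Sum over all integers $n,d$ with $n,n+3d\in[N]$. This gives twice the required sum, up to $O(N\log^4N)$. Apply Lemma 7 to the forms $r,\ s,\ 2s-r,\ 3s-2r$. It lets us replace each $\Lambda$ by $\Lambda_R$ with total error $O(N^{2-c})$, after decreasing $c$.

Expand using (1). For each tuple $(r_0,\dots,r_3)$, the function $\prod_i\mu(r_i)c_{r_i}(n+id)/\varphi(r_i)$ is 1-bounded and has period at most $R^4$ in both variables. Its sum is therefore $N^2/3$ times its mean, plus $O(NR^4)$. These errors total $O(NR^8)=O(N^{9/5})$.

For squarefree $r_i$, the mean is $\prod_p\sigma_p(\{i:p\mid r_i\})$, where
$$\sigma_p(I)=\mathbb E_{n,d\bmod p}\prod_{i\in I}\frac{1-p\,1_{p\mid n+id}}{p-1}.$$
We have $\sigma_p(I)=0$ if $|I|=1$. If $|I|\ge2$, then $\sigma_p(I)\ll p^{-2}$, because the forms are pairwise independent modulo $p\ge5$. So the tuples with least common multiple $m$ contribute $O(m^{-3/2})$ in absolute value.

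We may thus drop the conditions $r_i\le R$ from the sum of the means, at a cost of $O(R^{-1/2})$. The completed sum is
$$\prod_p\Big(\frac p{p-1}\Big)^4\,\mathbb P_{n,d\bmod p}\Big(p\nmid\prod_{i=0}^3(n+id)\Big)=4\cdot\frac98\prod_{p\ge5}\Big(1-\frac{3p-1}{(p-1)^3}\Big).$$
Multiplying by $N^2/6$ gives the stated main term. ∎

## References

- [EJLT] E. Eckels, S. Jin, A. Ledoan, B. Tobin, *Linnik's large sieve and the $L^1$ norm of exponential sums*, Bull. Lond. Math. Soc. 55 (2023), 843–853.
- [Ga] P. X. Gallagher, *A large sieve density estimate near $\sigma=1$*, Invent. Math. 11 (1970), 329–339.
- [Gol] D. A. Goldston, *The major arcs approximation of an exponential sum over primes*, Acta Arith. 92 (2000), 169–179.
- [Gow] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001), 465–588.
- [GT] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010), 1753–1850.
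- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [Le] J. Leng, *Improved quadratic Gowers uniformity for the Möbius function*, arXiv:2212.09635.
- [Li] B. Liu, *Improved zero-free half-planes for the quasi-Riemann hypothesis*, arXiv:2610.12234.
- [LSS] J. Leng, A. Sah, M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17995.
- [MTW] L. Matthiesen, J. Teräväinen, M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*, arXiv:2405.12190.
- [O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, 30 September 2026.
- [PP] S. Peluse, S. Prendiville, *Quantitative bounds in the nonlinear Roth theorem*, Invent. Math. 238 (2024).
- [PR] M. Pandey, M. Radziwiłł, *$L^1$ means of exponential sums with multiplicative coefficients. I*, Compos. Math. 162 (2026), 1247–1255.
- [S] P. Srivastav, *Log-free bounds on exponential sums over primes*, arXiv:2505.07803.
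- [Te] J. Teräväinen, *Quantitative Gowers uniformity of the primes in intervals of length $X^{5/8+\varepsilon}$*, arXiv:2610.03707.
- [TT] T. Tao, J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, arXiv:2107.02158.
- [V] R. C. Vaughan, *The $L^1$ mean of exponential sums over primes*, Bull. Lond. Math. Soc. 20 (1988), 121–123.
- [Z] *On the OpenAI proof that Landau–Siegel zeros do not exist*, arXiv:2610.15483.
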